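\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\law}{\mathcal{L}}

\begin{document}

\title{Gibbs measures are finitarily Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study finitary isomorphisms of stationary $\psi$-mixing processes of finite entropy. We prove that such a process is finitarily isomorphic to an i.i.d.\ process as soon as long repetitions of one word make its past and its future nearly independent. Without this condition, the same conclusion holds for the product of the process with any nontrivial finite-valued i.i.d.\ process. The condition is verified for Gibbs measures of H\"older potentials, and more generally of Walters potentials. This extends the Keane--Smorodinsky theorem from Markov chains to Gibbs measures with infinite memory. As a consequence, entropy classifies the H\"older equilibrium states of mixing Axiom A basic sets up to conjugacy by homeomorphisms between sets of full measure. The result also applies to continued fractions.
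\end{abstract}

\maketitle

\section{Introduction}

Let $X=(X_i)_{i\in\Z}$ be a stationary sequence with values in a countable alphabet. We call it a \emph{process} if $0<H(X_0)<\infty$. We write $h(X)$ for its entropy, $X_I$ for its restriction to $I\subset\Z$, and $P[w]$ for the probability of seeing the word $w$ at a given place. A factor map $\Phi$ from one process onto another is \emph{finitary} if, for almost every $x$, there is $n$ such that $\Phi(\cdot)_0$ is almost surely constant on the cylinder $[x_{-n}\cdots x_n]$. A \emph{finitary isomorphism} is an isomorphism which is finitary together with its inverse. Equivalently, it is a measure-preserving conjugacy which is a homeomorphism between two invariant sets of full measure. We write $X\cong Y$ if there is one, and we say that $X$ is \emph{finitarily Bernoulli} if $X\cong Y$ for some finite-valued i.i.d.\ process $Y$. Our aim is to decide whether Gibbs measures are finitarily Bernoulli.

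It is classical that they are measurably isomorphic to Bernoulli shifts \cite{Bowen}. Two negative results show that the finitary question is a different one. The first is an observation of Smorodinsky: return times of a finitary factor of an i.i.d.\ process have exponential tails (see \cite{AS}), whereas those of a measurable factor need not. The second is due to Gabor \cite{Gabor}, who constructed a finitary factor of an i.i.d.\ process which is not finitarily Bernoulli. Hence the regenerative constructions and finitary codings known for chains with long memory \cite{Lalley,CFF} do not answer the question. For recent work on finitary factors, see \cite{Spinka,CGT}.

On the positive side, Keane and Smorodinsky \cite{KS1} proved that finite-valued i.i.d.\ processes of equal entropy are finitarily isomorphic, and then that finite-state mixing Markov chains are finitarily Bernoulli \cite{KS2} (see also \cite{AJR}). Smorodinsky \cite{Sm} treated finitely dependent processes. Rudolph proposed an abstract criterion \cite{R1} and applied it to countable Markov chains with exponential return times \cite{R2}. In all these classes some finite pattern, or some finite gap, makes the past and the future \emph{exactly} independent. A Gibbs measure with infinite memory has in general no such property. To our knowledge the question has remained open for these measures, even for the volume of a nonlinear volume-preserving Anosov diffeomorphism.

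To state our result, recall that $X$ is \emph{$\psi$-mixing} if
$$
\psi(n):=\sup\left|\frac{\PP(A\cap B)}{\PP(A)\PP(B)}-1\right|\longrightarrow0,
$$
where the supremum is over the events $A\in\sigma(X_i,\,i\le0)$ and $B\in\sigma(X_i,\,i\ge n)$ of positive probability. The notation $a=e^{\pm\theta}b$ means $e^{-\theta}b\le a\le e^{\theta}b$.

\begin{theorem}\label{main}
Let $X$ be a process. Suppose\\
\indent {\rm (H1)} $X$ is $\psi$-mixing;\\
\indent {\rm (H2)} there are a nonempty word $u$, with $P[u^n]>0$ for all $n$, and numbers $\theta(n)\to0$ $(n\ge n_0)$ such that for all words $\alpha,\beta$
$$
P[\alpha u^n\beta]\,P[u^n]=e^{\pm\theta(n)}P[\alpha u^n]\,P[u^n\beta].
$$
Then $X$ is finitarily isomorphic to every finite-valued i.i.d.\ process of entropy $h(X)$.
\end{theorem}

No rate is required in (H1) or in (H2). Both conditions hold for the equilibrium state of a H\"older potential on a mixing subshift of finite type, and also for potentials of summable variation (Section 4). If only (H1) is assumed, an arbitrarily small amount of independent randomness is enough.

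\begin{theorem}\label{stable}
Let $X$ be a $\psi$-mixing process and let $Z$ be a finite-valued i.i.d.\ process independent of $X$. Then $(Z,X)$ is finitarily Bernoulli. In particular, for every $\epsilon>0$, $X$ is a finitary factor of a finite-valued i.i.d.\ process of entropy less than $h(X)+\epsilon$.
\end{theorem}

We do not know whether (H2) can be removed from Theorem \ref{main}. We give no estimate on the size of the coding windows. Their mean cannot be finite in general, even between two i.i.d.\ processes \cite{Parry}.

The proofs use the markers, the nested fillers and the marriage lemma of \cite{KS1}, written in the language of couplings as in del Junco \cite{dJ}. Two things are added. First, each partial matching is built so as to remain realizable when the two laws are perturbed by a factor close to $1$. At each level this tolerance is multiplied by a constant which does not depend on the length of the blocks, so approximate independence can replace exact independence. Second, we never have to match the markers of two different processes. Instead we prove an isomorphism theorem relative to a common marker process (Theorem \ref{relative}) and use it twice, exchanging the roles of base and fibre.

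As an application, we obtain an almost everywhere continuous form of the Bernoulli theorem for hyperbolic systems.

\begin{theorem}\label{axiomA}
Let $\Lambda$ be a topologically mixing basic set of an Axiom A diffeomorphism $T$, not reduced to a point, and let $\mu$ be the equilibrium state of a H\"older function on $\Lambda$. Then $(\Lambda,T,\mu)$ is conjugate to every Bernoulli shift on a finite alphabet with entropy $h_\mu(T)$, by a measure-preserving homeomorphism between invariant sets of full measure.
\end{theorem}

Section 2 contains the relative theorem. Theorems \ref{main} and \ref{stable} are deduced from it in Section 3. In Section 4 we verify (H1) and (H2) for Gibbs measures and prove Theorem \ref{axiomA}. The last section treats continued fractions.

\section{Isomorphism over a skeleton}

For two probability measures on a countable set, we write $\nu\approx_\epsilon\mu$ if $\nu=e^{\pm\epsilon}\mu$ at every point. This relation is preserved by taking images, and by averaging over $\nu$. Conditioning both measures on the same event at most doubles $\epsilon$.

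\subsection{Skeletons and cells}
A \emph{skeleton} is an ergodic finite-valued process $E$ with two additional data. The first is a set of letters, called \emph{markers}. The second is a sequence $e^*$ indexed by $\Z$, whose non-marker letters occupy a finite nonempty interval $J$, and all of whose finite subwords have positive probability.

A \emph{run} is a maximal interval on which $E$ takes marker values. Almost surely all runs are finite, and arbitrarily long runs occur on both sides of the origin. An \emph{$r$-cell} is the interval $C$ lying strictly between two consecutive runs of length at least $r$. Let $\hat C$ be $C$ enlarged by $r$ sites on each side. The word $E_{\hat C}$ is the \emph{type} of the cell, and it shows by itself that $C$ is an $r$-cell. We consider only types of positive probability, and we identify words which differ by a translation.

If $r'\le r$, the $r'$-cells contained in an $r$-cell $C$ are called its \emph{subcells}. Their positions and types are determined by the type of $C$. If $D$ is a subcell, then $\hat D$ meets no other subcell. An $r$-cell is \emph{spare} if its type is the restriction of $e^*$ to $J$ enlarged by $r$ sites on each side. A spare $r$-cell is also a spare $r'$-cell for every $r'\le r$.

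Let $X$ be a process such that $(E,X)$ is stationary and ergodic. For an $r$-cell $C$, put
$$
\mu_C=\mu_C^X=\law(X_C\mid E_{\hat C}).
$$
This law depends only on $r$ and on the type. For $M\subset C$ we write $\mu_C(x_M)$ for the probability of $x_M$ under the marginal of $\mu_C$ on $M$. We say that $X$ is \emph{admissible} over $E$ if\\
\indent (A1) there are numbers $\epsilon(r)\to0$ such that, for all large $r$, almost surely for every $r$-cell $C$,
$$
\law(X_C\mid E,X_{\Z\setminus\hat C})\approx_{\epsilon(r)}\mu_C;
$$
\indent (A2) $\mu_C$ is not a point mass when $C$ is spare.\\
We put $h(X|E)=h(E,X)-h(E)$.

\begin{theorem}\label{relative}
Let $X$ and $Y$ be admissible over the same skeleton $E$, with $h(X|E)=h(Y|E)$. Then there is a finitary isomorphism from $(E,X)$ to $(E,Y)$ which leaves $E$ unchanged.
\end{theorem}

\subsection{Some lemmas}
The first two lemmas are standard, and their proofs are recalled in Subsection \ref{appendix}. The first is a form of the marriage lemma of \cite{KS1}.

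\begin{lemma}\label{marriage}
Let $\lambda$ be a finite measure on a product $U\times V$ of finite sets. There is a measure $\lambda'$ with the same marginals, and with support contained in that of $\lambda$, such that at most $|V|$ points of $U$ have more than one partner in the support of $\lambda'$.
\end{lemma}

\begin{lemma}\label{SMB}
Let $W$ be an ergodic process. Almost surely
$$-|I|^{-1}\log P[W_I]\to h(W)$$
as $|I|\to\infty$, where $I$ ranges over the intervals containing $0$.
\end{lemma}

In the next two lemmas $X$ is admissible over $E$ and $h=h(X|E)$.

\begin{lemma}\label{flag}
There are $r_0\ge1$, $\kappa\in(0,1)$ and a word $x_*$ such that, for every $r\ge r_0$ and every spare $r$-cell $F$,
$$
\kappa\le\PP(X_F=x_*\mid E,X_{\Z\setminus\hat F})\le1-\kappa .
$$
In particular, every word on $F$ has conditional probability at most $1-\kappa$.
\end{lemma}

\begin{proof}
Take $r_0$ such that (A1) holds with $\epsilon(r_0)\le1$. Spare $r_0$-cells have a single type, and by (A2) some word $x_*$ has mass $p\in(0,1)$ under the corresponding law. Applying (A1) to $x_*$ and to its complement gives the claim for $r=r_0$, with $\kappa=e^{-1}\min(p,1-p)$. For $r>r_0$ the cell $F$ is still a spare $r_0$-cell and we condition on less, so the claim follows by averaging.
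\end{proof}

Fix $r'\ge r_0$. For an $r$-cell $C$ with $r\ge r'$, consider its $r'$-subcells. Let $K$ be the union of those which are not spare. If there is a spare one, let $F$ be the leftmost and put $M=C\setminus\hat F$. Then $K\subset M$. Let $\rho>0$ be the frequency of spare $r'$-cells and put $\beta=\kappa\rho/3$. The following lemma says that $M$ carries more information than $K$.

\begin{lemma}\label{entropy}
With probability tending to $1$ as $r\to\infty$, the origin lies in an $r$-cell $C$ having a spare subcell and, with $n=|C|$,
$$
\mu_C(X_M)\le e^{-(h-\beta)n},\qquad \mu_C(X_K)\ge e^{-(h-2\beta)n}.
$$
In particular $h>0$.
\end{lemma}

\begin{proof}
Since runs are finite, almost surely the $r$-cell $C$ containing $0$ exists for large $r$ and increases to $\Z$. It is followed by $r$ markers, while non-markers have positive frequency. The ergodic theorem thus gives $r=o(n)$, so $|\hat C|=(1+o(1))n$. Now
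$$
\frac{P[(E,X)_{\hat C}]}{P[E_{\hat C}]}\le\mu_C(X_C)\le\frac{P[(E,X)_{C}]}{P[E_{\hat C}]},
$$
and Lemma \ref{SMB} yields
\begin{equation}\label{AEP}
\mu_C(X_C)=e^{-(h+o(1))n}\qquad\text{a.s.}
\end{equation}

By the ergodic theorem, the number $m$ of spare subcells of $C$ is $(\rho+o(1))n$. By Lemma \ref{flag}, under $\mu_C$ the word on a spare subcell has conditional probability at most $1-\kappa$, given the words on any family of other subcells. Hence $\mu_C(X_C)\le e^{-\kappa m}\mu_C(X_K)$. With (\ref{AEP}) this gives the second inequality, which forces $h\ge2\beta>0$.

For the first inequality, put $G=C\setminus M$, so that $|G|\le|J|+2r'$, and put $q(x_G)=\prod_{i\in G}P[x_i]$. The function $x\mapsto\mu_C(x_M)q(x_G)$ has total sum $1$. Therefore, given the position and the type of $C$, we have
$$
\mu_C(X_C)\ge e^{-\sqrt n}\mu_C(X_M)\,q(X_G)
$$
with probability at least $1-e^{-\sqrt n}$. Since $-\log P[X_0]$ is integrable, almost surely $\max_{i\in C}(-\log P[X_i])=o(n)$, so $q(X_G)=e^{-o(n)}$. We conclude by (\ref{AEP}).
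\end{proof}

\subsection{Proof of Theorem \ref{relative}}
Let $h$ be the common relative entropy. We take the same $\epsilon(\cdot)$, $r_0$ and $\kappa$ for $X$ and $Y$, with $\epsilon(r_0)\le1/2$, and we denote by $x_*$ and $y_*$ the words given by Lemma \ref{flag}. Put
$$
t=\kappa/4,\qquad \delta_j=(\kappa/64)^j\quad(j\ge0).
$$
We shall choose $r_0<r_1<\cdots$ with $\epsilon(r_j)\le\delta_j/2$. The $r_j$-cells are called cells of \emph{level} $j$, and the subcells of a cell of level $j$ are always taken at level $j-1$.

A set $R$ of pairs $(x,y)$ of words on a cell $C$ is called \emph{$\delta$-flexible} if any two probability measures $\nu\approx_\delta\mu_C^X$ and $\nu'\approx_\delta\mu_C^Y$ have a coupling concentrated on $R$. To each cell $C$ of level $j$ we attach a set $R_C$, depending only on $j$ and on the type, such that\\
\indent (P1) if $(x,y)\in R_C$, then $(x_D,y_D)\in R_D$ for every subcell $D$;\\
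\indent (P2) $R_C$ is $\delta_j$-flexible;\\
\indent (P3) if $C$ is spare, then $R_C$ contains all pairs.\\
At level $0$ we let $R_C$ contain all pairs. Suppose that level $j-1$ has been treated. We describe level $j$ for odd $j$. For even $j$, exchange $X$ and $Y$.

\medskip
{\bf Step 1: gluing the subcells.} Let $C$ be a cell of level $j$ with subcells $D_1,\dots,D_m$, and let
$$
R_C^0=\{(x,y):(x_{D_i},y_{D_i})\in R_{D_i}\ \text{for all }i\}.
$$
We claim that $R_C^0$ is $\delta_{j-1}/4$-flexible.

Let $\nu\approx_{\delta_{j-1}/4}\mu_C^X$ and $\nu'\approx_{\delta_{j-1}/4}\mu_C^Y$. The subcells $D_1,\dots,D_{i-1}$ lie outside $\hat D_i$. By (A1) and averaging, the law of $x_{D_i}$ given $x_{D_1},\dots,x_{D_{i-1}}$ under $\mu_C^X$ is $\approx_{\delta_{j-1}/2}\mu_{D_i}^X$. The corresponding conditional law under $\nu$ is therefore $\approx_{\delta_{j-1}}\mu_{D_i}^X$. The same holds for $\nu'$. So by (P2) we can draw the pairs $(x_{D_i},y_{D_i})\in R_{D_i}$ one after the other, in such a way that, given all earlier pairs, $x_{D_i}$ has its conditional law under $\nu$ and $y_{D_i}$ has its conditional law under $\nu'$. We then draw the remaining letters of $x$ and of $y$ separately, from their conditional laws under $\nu$ and $\nu'$. This is the required coupling.

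If $C$ has no spare subcell, we put $R_C=R_C^0$. In Steps 2 and 3 we assume that it has one.

\medskip
{\bf Step 2: a partial matching.} Define $K,F,M,\beta$ as before Lemma \ref{entropy}, with $r'=r_{j-1}$, and let $n=|C|$. We call the words $\xi=x_M$ \emph{rows} and the words $\eta=y_K$ \emph{columns}. By (P3), whether $(x,y)\in R_C^0$ depends only on $(x_K,y_K)$, hence only on $(\xi,\eta)$. When it is so, we say that $\xi$ and $\eta$ are \emph{compatible}. By Step 1 there is a coupling $\lambda$ of the $\mu_C^X$-law of $\xi$ and the $\mu_C^Y$-law of $\eta$ which is concentrated on compatible pairs. Put
$$
U_0=\{\xi:\mu_C^X(\xi)\le e^{-(h-\beta)n}\},\qquad
V=\{\eta:\mu_C^Y(\eta)\ge e^{-(h-2\beta)n}\}.
$$
Let $a$ and $b$ be the probabilities of the complements of $U_0$ and $V$. We have $|V|\le e^{(h-2\beta)n}$. Choose a finite set $U\subset U_0$ of probability at least $1-a-1/n$. Apply Lemma \ref{marriage} to the restriction of $\lambda$ to $U\times V$, and leave $\lambda$ unchanged elsewhere. We obtain a coupling $\lambda'$ of the same two laws, still concentrated on compatible pairs.

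We say that a row $\xi$ of positive probability is \emph{decided} if there is a column $\phi(\xi)$, necessarily unique, such that
\begin{equation}\label{decided}
\lambda'(\xi,\phi(\xi))\ge(1-t)\,\mu_C^X(\xi).
\end{equation}
An undecided row either lies outside $U$, or lies in $U$ and has several partners in $V$, or sends more than a fraction $t$ of its mass outside $V$. So the undecided rows have total probability at most
$$
a+\frac1n+|V|e^{-(h-\beta)n}+\frac bt\le a+\frac1n+e^{-\beta n}+\frac bt .
$$
By Lemma \ref{entropy}, applied to $X$ and to $Y$, this bound tends to $0$ in probability for the cell containing the origin as $r_j\to\infty$. We may thus fix $r_j>r_{j-1}$, with $\epsilon(r_j)\le\delta_j/2$, so that
\begin{equation}\label{good}
\PP\left(\begin{array}{c}0\text{ lies in a cell of level }j\text{ which has a spare subcell}\\ \text{and whose row }X_M\text{ is decided}\end{array}\right)\ge1-2^{-j}.
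\end{equation}

\medskip
{\bf Step 3: the new constraint.} We enforce the matching only when the spare subcell carries the word $x_*$:
$$
R_C=\{(x,y)\in R_C^0:\ y_K=\phi(x_M)\ \text{ if $x_M$ is decided and }x_F=x_*\}.
$$
Property (P1) is clear. So is (P3), because $K$ is empty when $C$ is spare.

To prove (P2), let $\nu\approx_{\delta_j}\mu_C^X$ and $\nu'\approx_{\delta_j}\mu_C^Y$. Write
$$
\nu=(1-t)\mu_C^X+t\tilde\nu,\qquad \nu'=(1-t)\mu_C^Y+t\tilde\nu' .
$$
The densities $\tilde\nu/\mu_C^X$ and $\tilde\nu'/\mu_C^Y$ differ from $1$ by at most $2\delta_j/t=\delta_{j-1}/8$. Hence $\tilde\nu$ and $\tilde\nu'$ are probability measures, with $\tilde\nu\approx_{\delta_{j-1}/4}\mu_C^X$ and $\tilde\nu'\approx_{\delta_{j-1}/4}\mu_C^Y$. By Step 1, their row law and column law have a coupling $\tilde\lambda$ on compatible pairs. Then
$$
\Gamma=(1-t)\lambda'+t\tilde\lambda
$$
couples the $\nu$-law of $\xi$ with the $\nu'$-law of $\eta$, on compatible pairs. For a decided row, (\ref{decided}) gives
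$$
\Gamma(\xi,\phi(\xi))\ge(1-t)^2\mu_C^X(\xi)\ge(1-\kappa/2)\,\mu_C^X(\xi).
$$
On the other hand, $M$ lies outside $\hat F$ and $\delta_j\le\kappa/64$, so Lemma \ref{flag} gives
$$
\nu(x_M=\xi,\ x_F=x_*)\le e^{\delta_j}(1-\kappa)\,\mu_C^X(\xi)\le(1-\kappa/2)\,\mu_C^X(\xi).
$$
For each row $\xi$, the restriction of $\nu$ to $\{x_M=\xi\}$ and the measure $\Gamma(\xi,\cdot)$ have the same mass, so we can couple them. If $\xi$ is decided, the last two inequalities allow us to do this in such a way that every $x$ with $x_F=x_*$ is sent to $\phi(\xi)$. Finally, complete the column $\eta$ to a word $y$ according to $\nu'(\cdot\mid y_K=\eta)$. This couples $\nu$ and $\nu'$ on $R_C$, and the induction is finished.

\medskip
{\bf Step 4: the two maps.} Let $C_j$ be the cell of level $j$ containing $0$, when it exists, and let $K_j,F_j,M_j$ be the associated sets. We say that an odd level $j$ \emph{acts} at $0$ if $0\in K_j$, $F_j$ exists, $X_{M_j}$ is decided and $X_{F_j}=x_*$.

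Almost surely some odd level acts at $0$. Indeed, by (\ref{good}), its analogue for even levels and the Borel--Cantelli lemma, $F_j$ exists for all large $j$ and $X_{M_j}$ is decided for all large odd $j$. Moreover, for large $j$ the cell $C_{j-1}$ is too long to be spare, so $0\in K_j$ and $C_{j-1}$ is disjoint from $\hat F_j$. For such $j$, Lemma \ref{flag} gives
$$
\PP(X_{F_j}=x_*\mid E,X_{C_{j-1}})\ge\kappa .
$$
The cells $F_i$ with $i<j$ are contained in $C_{j-1}$, and all these cells are determined by $E$. Conditioning on $E$, we conclude that almost surely $X_{F_j}=x_*$ for infinitely many odd $j$.

Let $j$ be the first odd level which acts at $0$, and define $\Phi(E,X)_0$ as the letter of $\phi(X_{M_j})$ at the site $0$. Both $j$ and this letter can be read from $(E,X)_{\hat C_j}$. Defining the other coordinates by translation, we get an almost everywhere defined map $\Phi$ which is finitary and commutes with the shift. The even levels define in the same way a finitary map $\Psi(E,Y)$.

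Fix a typical value $e$ of $E$, and let $P_e^X,P_e^Y$ be the conditional laws of $X$ and $Y$. By (A1), for large $j$ their marginals on $C_j$ are $\approx_{\delta_j}\mu_{C_j}^X$ and $\approx_{\delta_j}\mu_{C_j}^Y$. By (P2) these marginals have a coupling on $R_{C_j}$, which we extend to a coupling $Q_j$ of $P_e^X$ and $P_e^Y$. The sequence $(Q_j)$ is tight because its marginals are fixed. Let $Q$ be a weak limit point, which is again a coupling of $P_e^X$ and $P_e^Y$.

Any cell $D$, of any level, is contained in $C_j$ for large $j$. By (P1), the event $\{(x_D,y_D)\in R_D\}$ then has full $Q_j$-measure. This event is closed, so it has full $Q$-measure. By the definition of the sets $R_D$, it follows that
$$
y=\Phi(e,x)\quad\text{and}\quad x=\Psi(e,y)\qquad Q\text{-a.s.}
$$
Thus, for almost every $e$, the map $\Phi(e,\cdot)$ sends $P_e^X$ to $P_e^Y$ and has inverse $\Psi(e,\cdot)$. The map $(e,x)\mapsto(e,\Phi(e,x))$ is the required isomorphism. $\Box$

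\subsection{Appendix}\label{appendix}
\mbox{}

{\bf Proof of Lemma \ref{marriage}.} Among the measures having the marginals of $\lambda$ and supported in its support, take $\lambda'$ with minimal support. View this support as a bipartite graph. It has no cycle, for otherwise we could add and subtract a constant alternately along the cycle until an edge disappears. Root each tree having an edge at a point of $V$. A point of $U$ with two partners has a child in $V$, and distinct points have distinct children. $\Box$

\medskip
{\bf Proof of Lemma \ref{SMB}.} We follow Breiman \cite{Breiman}. Let $T$ be the shift and $g_k=-\log\PP(W_0\mid W_{-k},\dots,W_{-1})$. Then $g_k$ converges almost surely to a function $g$ with mean $h(W)$, and $\sup_kg_k$ is integrable \cite{Chung}. Put $G_N=\sup_{k\ge N}|g_k-g|$. If $s=\min I$, then $-\log P[W_I]=\sum_{i\in I}g_{i-s}\circ T^i$, so
$$
\Big|\log P[W_I]+\sum_{i\in I}g\circ T^i\Big|\le\sum_{i\in I}G_N\circ T^i+N\max_{i\in I}G_0\circ T^i .
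$$
Apply the ergodic theorem to $T$ and $T^{-1}$. The averages of $g$ over $I$ tend to $h(W)$, and the right side is $(\mathbb{E}G_N+o(1))|I|$. It remains to note that $\mathbb{E}G_N\to0$. $\Box$

\section{$\psi$-mixing processes}

{\bf Proof of Theorem \ref{stable}.} Let $b\ne c$ be two letters of $Z$ of positive probability. We make $Z$ a skeleton, with $b$ as the only marker and $e^*=\cdots bbcbb\cdots$. The pair $(Z,X)$ is mixing, and $\mu_C$ is the law of $X_C$. Condition (A2) holds because $X_0$ is not constant.

Let $A$ and $B$ be cylinders of $X$ situated to the left and to the right of $\hat C$. If $\psi(r)<1$, put $\gamma=-\log(1-\psi(r))$. Then
\begin{align*}
\PP(A\cap\{X_C=x\}\cap B)&=e^{\pm2\gamma}\,\PP(A)\,P[x]\,\PP(B),\\
\PP(A\cap B)&=e^{\pm\gamma}\,\PP(A)\,\PP(B).
\end{align*}
By martingale convergence and the independence of $X$ and $Z$, (A1) holds with $\epsilon(r)=3\gamma$. So $X$ is admissible over $Z$, and $h(X)=h(X|Z)>0$ by Lemma \ref{entropy}.

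Let $Y$ be a finite-valued i.i.d.\ process of entropy $h(X)$, independent of $Z$. It is admissible for the same reasons, and Theorem \ref{relative} gives $(Z,X)\cong(Z,Y)$. For the last assertion, take $h(Z)<\epsilon$. $\Box$

\medskip
For Theorem \ref{main} we have to find a skeleton inside $X$.

\begin{proposition}\label{inside}
If $X$ satisfies {\rm (H1)} and {\rm (H2)}, there is a skeleton $E$ such that $E_i$ is a fixed function of $X_{[i-\ell,i+\ell]}$ for some $\ell$, and $X$ is admissible over $E$.
\end{proposition}

\begin{proof}
Let $z$ be the periodic sequence $\cdots uuu\cdots$, with a copy of $u$ starting at the site $1$, and let $p\le|u|$ be its least period. A subword of $z$ of length at least $p$ determines its position modulo $p$. Put $w=u^{n_0}$.

We first construct two local perturbations of $z$. Choose $g$ with $\psi(g)<1$. Cylinders of positive probability at mutual distances at least $g$ then have an intersection of positive probability. Let $L$ be a multiple of $|u|$. Prescribe $w$ just before and just after $[1,L]$, and one of two fixed letters of positive probability at each of the sites $g,2g,\dots,kg$, where $k=\lfloor L/g\rfloor-1$. We find at least $2^k$ words $v$ of length $L$ with $P[wvw]>0$. Fix $L$ so large that $2^k>L^2+1$. Then two of these words, $v\ne v'$, both different from $z_{[1,L]}$, have the same first site $f$ and the same last site $l$ of disagreement with $z$. Let $\bar v,\bar v'$ be the sequences obtained from $z$ by writing $v,v'$ on $[1,L]$. By (H2) with $n=n_0$, all their finite subwords have positive probability.

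Put $\ell=L+|u|$. Define $E_i=X_{[i-\ell,i+\ell]}$ if this word occurs in $z$, and $E_i=0$ otherwise. The markers are the values other than $0$. A window of length $2\ell+1$ contains $p$ consecutive sites outside $[1,L]$. Hence a window of $\bar v$ or of $\bar v'$ occurs in $z$ only if it agrees with $z$ at its own position. It follows that $\bar v$ and $\bar v'$ have the same image $e^*$, whose zeros fill the interval $J=[f-\ell,l+\ell]$. So $E$ is a skeleton. Since $\bar v$ and $\bar v'$ differ on $J$, (A2) holds.

To verify (A1), fix an interval $C$ and a type $e$ of $r$-cell, with $r\ge\ell$ and $n:=\lfloor r/|u|\rfloor-1\ge n_0$. Let $I$ be $\hat C$ enlarged by $\ell$ sites on each side. The word $E_{\hat C}$ is a function of $X_I$, and its marker letters determine $X_{I\setminus C}$. Thus
$$
\{E_{\hat C}=e\}=\{X_{I\setminus C}=\omega,\ X_C\in S\}
$$
for some pattern $\omega$ and some set $S$ of words. Windows of adjacent markers overlap in at least $p$ sites, so each of the two parts of $\omega$ is a subword of $z$ and contains a copy of $u^n$. Fix these two copies, and let $\beta$ and $\beta'$ be the words separating them from $C$. Two applications of (H2) give, for all words $\alpha,\alpha'$ and $x$,
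$$
P[\alpha u^n\beta x\beta'u^n\alpha']=e^{\pm2\theta(n)}\,\frac{P[\alpha u^n]\,P[u^n\alpha']}{P[u^n]^2}\,P[u^n\beta x\beta'u^n].
$$
Let $\pi$ be the probability measure on $S$ proportional to $P[u^n\beta x\beta'u^n]$. Normalizing, and using martingale convergence, we obtain
$$
\law(X_C\mid E_{\hat C}=e,\ X_{\Z\setminus C})\approx_{4\theta(n)}\pi .
$$
Since $r\ge\ell$, the restriction of $E$ to $\Z\setminus\hat C$ is a function of $X_{\Z\setminus C}$. Therefore, on $\{E_{\hat C}=e\}$, both $\law(X_C\mid E,X_{\Z\setminus\hat C})$ and $\mu_C$ are averages of the above conditional laws. This proves (A1) with $\epsilon(r)=8\theta(n)$.
\end{proof}

{\bf Proof of Theorem \ref{main}.} Let $E$ be given by Proposition \ref{inside}. Since $E$ is a block factor of $X$, we have $X\cong(E,X)$, and $E$ is a $\psi$-mixing process. By Lemma \ref{entropy}, $h(X|E)>0$. Let $Z$ be a finite-valued i.i.d.\ process of entropy $h(X|E)$, independent of $E$. It is admissible over $E$, with $\epsilon(r)=0$. By Theorem \ref{relative},
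$$
X\cong(E,X)\cong(E,Z).
$$
Now take $Z$ as the base. Theorem \ref{stable}, applied to the $\psi$-mixing process $E$, shows that $(E,Z)$ is finitarily Bernoulli. A composition of finitary isomorphisms is finitary, so $X\cong Y$ for some finite-valued i.i.d.\ process $Y$, of entropy $h(X)$. By \cite{KS1}, $Y$ is finitarily isomorphic to every other such process. $\Box$

\section{Gibbs measures and hyperbolic diffeomorphisms}

\subsection{Subshifts of finite type}
Let $(\Sigma,\sigma)$ be a one-sided topologically mixing subshift of finite type with more than one point. For $\varphi\in C(\Sigma)$, put $S_n\varphi=\sum_{i<n}\varphi\circ\sigma^i$, and let ${\rm var}_k\varphi$ be the largest oscillation of $\varphi$ on a cylinder of length $k$. We say that $\varphi$ satisfies the \emph{Walters condition} if
$$
\lim_{k\to\infty}\ \sup_{n\ge1}\ {\rm var}_{n+k}(S_n\varphi)=0 .
$$
This holds when $\sum_k{\rm var}_k\varphi<\infty$, and in particular when $\varphi$ is H\"older.

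We use the following theorem of Walters \cite{Walters} (see \cite{Bowen} for the H\"older case). Such a $\varphi$ has a unique equilibrium state $\mu$, which is mixing and has full support. Moreover, there are $\lambda>0$ and a continuous function $f>0$ such that, with $g=e^\varphi f/(\lambda\,f\circ\sigma)$,
\begin{equation}\label{gmeasure}
\mu[\alpha w]=\int_{[w]}\exp\big(S_{|\alpha|}\log g\,(\alpha y)\big)\,d\mu(y)
\end{equation}
for all nonempty words $\alpha,w$ such that $\alpha w$ is allowed.

\begin{theorem}\label{Gibbs}
If $\varphi$ satisfies the Walters condition, the two-sided process defined by its equilibrium state is finitarily Bernoulli.
\end{theorem}

\begin{proof}
We have $S_n\log g=S_n\varphi+\log f-\log f\circ\sigma^n-n\log\lambda$, and $\log f$ is uniformly continuous. Hence
$$
\vartheta(k):=\sup_{n\ge1}{\rm var}_{n+k}(S_n\log g)\longrightarrow0 .
$$
Suppose that $\alpha w$ and $w\beta$ are allowed. By (\ref{gmeasure}), the ratios $P[\alpha w\beta]/P[w\beta]$ and $P[\alpha w]/P[w]$ are averages of the same function over two subsets of $[w]$. The logarithm of this function oscillates by at most $\vartheta(|w|)$ on $[w]$. So
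\begin{equation}\label{W}
P[\alpha w\beta]\,P[w]=e^{\pm\vartheta(|w|)}P[\alpha w]\,P[w\beta].
\end{equation}
If $\alpha w$ or $w\beta$ is not allowed, both sides vanish. Taking $w=u^n$, where $u$ is the period of any periodic point, we get (H2).

For (H1), let $w,w'$ be allowed words of length $k$. Apply (\ref{W}) twice and sum over the words $c$ of length $N$:
$$
\sum_cP[\alpha wcw'\beta]=e^{\pm2\vartheta(k)}P[\alpha w]\,P[w'\beta]\ \frac{\sum_cP[wcw']}{P[w]\,P[w']} .
$$
Since $\mu$ is mixing and there are finitely many pairs $(w,w')$, the last quotient tends to $1$ uniformly as $N\to\infty$. The estimate extends from cylinders to all past and future events. Thus $\limsup_N\psi(N)\le e^{2\vartheta(k)}-1$ for every $k$, and Theorem \ref{main} applies.
\end{proof}

\subsection{Axiom A diffeomorphisms}
\mbox{}

{\bf Proof of Theorem \ref{axiomA}.} We use the following facts from \cite[Chapters 1, 3 and 4]{Bowen}. A Markov partition of $\Lambda$ gives a mixing two-sided subshift of finite type and a H\"older semiconjugacy $\Pi$ from it onto $\Lambda$. The measure $\mu$ is the image under $\Pi$ of the equilibrium state of a H\"older potential, which may be taken to depend only on the nonnegative coordinates. The points whose orbit meets the boundary of the partition form a $\mu$-null set, and every other point has a single preimage.

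On this set of full measure $\Pi^{-1}$ is continuous, because each of its coordinates is locally constant there. It remains to compose $\Pi^{-1}$ with the finitary isomorphism given by Theorem \ref{Gibbs} and \cite{KS1}. $\Box$

\medskip
The volume of a topologically mixing volume-preserving $C^2$ Anosov diffeomorphism is the equilibrium state of a H\"older function \cite{Bowen}. We get the following classification.

\begin{corollary}
Two topologically mixing volume-preserving $C^2$ Anosov diffeomorphisms have the same metric entropy if and only if they are conjugate by a homeomorphism between invariant sets of full volume which preserves the normalized volume.
\end{corollary}

\section{Continued fractions}

We end with an example on an infinite alphabet. Under the Gauss measure $d\gamma=dy/((1+y)\log2)$, the partial quotients of $y\in(0,1)$ form a stationary sequence. Let $A=(A_i)_{i\in\Z}$ be its two-sided extension. Its one-dimensional law has finite entropy, since $\PP(A_0=k)$ is of order $k^{-2}$. It is classical that $A$ is $\psi$-mixing and that $h(A)=\pi^2/(6\log2)$ (see \cite{IK}).

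\begin{theorem}
The process $A$ is finitarily isomorphic to every finite-valued i.i.d.\ process of entropy $\pi^2/(6\log2)$.
\end{theorem}

\begin{proof}
Only (H2) has to be checked. The inverse branch of the Gauss map associated with a word $\alpha$ is $f_\alpha(y)=(p+p'y)/(q+q'y)$, where $0\le q'\le q$ and $|f_\alpha'(y)|=(q+q'y)^{-2}\le1$. Therefore
$$
P[\alpha w]=\int_{[w]}g_\alpha\,d\gamma,\qquad
g_\alpha(y)=\frac{1+y}{(1+f_\alpha(y))(q+q'y)^2},
$$
and $|(\log g_\alpha)'|\le4$ for every $\alpha$. The argument which gave (\ref{W}) now gives (H2) for the one-letter word $u=1$, with $\theta(n)$ equal to four times the length of the interval $[1^n]$. This length tends to $0$.
\end{proof}

Since $\log10<\pi^2/(6\log2)<\log11$, the i.i.d.\ process can be taken on eleven letters, and on no fewer.

\end{document}
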